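\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\perm}{Sym}
\DeclareMathOperator{\alt}{Alt}
\DeclareMathOperator{\ssl}{SL}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\aut}{Aut}
\DeclareMathOperator{\out}{Out}
\DeclareMathOperator{\frat}{Frat}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\der}{Der}
\DeclareMathOperator{\ran}{rank}
\DeclareMathOperator{\vol}{vol}
\newcommand{\eps}{\varepsilon}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Generating graph]{The diameter of the generating graph\\ of an arbitrary finite group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there is an absolute constant $D$ such that, for every finite 2-generated group $G$, the non-isolated vertices of the generating graph of $G$ form at most $D$ connected components, each of diameter at most $D$. The components are determined by a quotient of $G$ of bounded order, and they form a family of expanders. This contradicts a published lower bound for the diameter in direct powers of $\ssl(2,2^p)$, so for those groups we also give a short separate proof with an explicit constant.
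\end{abstract}
\maketitle

\section{Introduction}

In the generating graph of a finite group $G$, two distinct nontrivial elements are adjacent when they generate $G$. We write $\Delta(G)$ for the graph that remains after deleting the isolated vertices. For a 2-generated soluble group, Crestani and Lucchini \cite{CL1} showed that $\Delta(G)$ is connected, and Lucchini \cite{Lu1} obtained the sharp bound $\diam(\Delta(G))\leq 3$. The diameter is at most 2 if $G$ is simple \cite{BGK} or, more generally, if all proper quotients of $G$ are cyclic \cite{BGH}. Lucchini and Nemmi \cite{LN} proved connectivity for all but finitely many almost simple groups, and reduced the general connectivity conjecture to groups with trivial soluble radical. In this paper we bound the diameter with no assumption on the structure of $G$.

\begin{thm}\label{main}
There is an absolute constant $D$ such that, for every 2-generated finite group $G$, the graph $\Delta(G)$ has at most $D$ connected components and each of them has diameter at most $D$.
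\end{thm}

Such a bound was thought to be impossible. According to \cite[Theorem 5.4]{CL2}, as quoted in the introduction of \cite{Lu1}, the largest 2-generated direct power $G$ of $\ssl(2,2^p)$ satisfies $\diam(\Delta(G))\geq 2^{p-2}-1$ for all large primes $p$. That statement is incorrect. So that this can be checked independently of the rest of the paper, we begin in Section \ref{example} with a direct proof that these graphs have diameter less than $1600$.

We deduce Theorem \ref{main} from a lifting theorem. A \emph{walk} of length $k$ in $G$ is a sequence $g_0,\dots,g_k$ with $\langle g_{i-1},g_i\rangle=G$ for $1\leq i\leq k$. An element is \emph{non-isolated} if it belongs to a generating pair. If $K$ is normal in $G$, we say that $(G,K)$ has the \emph{$k_0$-lifting property} if the following holds: for every walk $g_0K,\dots,g_kK$ in $G/K$ with $k\geq k_0$, and all non-isolated $x\in g_0K$ and $y\in g_kK$, there is a walk $x=x_0,\dots,x_k=y$ in $G$ with $x_i\in g_iK$ for all $i$.

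\begin{thm}\label{lifting}
There are absolute constants $a$ and $k_0$ such that every 2-generated finite group $G$ has a normal subgroup $K$ of index at most $a$ for which $(G,K)$ has the $k_0$-lifting property.
\end{thm}

\begin{cor}\label{connected}
If a 2-generated finite group $G$ has no nonabelian chief factor of order at most $a$, then $\Delta(G)$ is connected and $\diam(\Delta(G))\leq D$.
\end{cor}

For a set $A$ of vertices, let $\vol(A)$ be the sum of their degrees.

\begin{cor}\label{expander}
Let $G$ be a noncyclic 2-generated finite group and $\Omega$ a component of $\Delta(G)$. If $A\subseteq\Omega$ and $\vol(A)\leq\vol(\Omega)/2$, then at least $\vol(A)/2D$ edges join $A$ to $\Omega\setminus A$.
\end{cor}

\begin{cor}\label{profinite}
Theorem \ref{main} also holds for 2-generated profinite groups, with generation understood topologically.
\end{cor}

In particular, the profinite example with uncountably many components in \cite{Lu2} cannot be correct either. We do not compute the constants, and we do not examine the finitely many groups of order at most $a$, to which Theorem \ref{lifting} reduces the connectivity conjecture.

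As in \cite{Lu1}, walks are lifted through one crown at a time, and their length must not increase in the process. The main new step is to do this for a nonabelian crown, where it becomes a problem of routing a permutation through a network (Section \ref{networks}). Routing by matchings goes back to \cite{ACG}, and we borrow from combinatorics the idea of setting aside a flexible ``absorbing'' substructure. In Section \ref{monolithic} we check that the networks coming from groups have the required properties. This depends on the classification of the finite simple groups, and includes results from \cite{FGG} and \cite{CLN} which have already been applied to the connectivity problem \cite{CLN,LN}. Abelian crowns are treated in Section \ref{linear}.

\section{Direct powers $G$ of $\ssl(2,2^p)$ with $\diam(\Delta(G))<1600$}\label{example}

We first prove two lemmas on wreath products, which will be used again in the general case. Let a finite group $C$ act freely on the right on a finite set $P$, with $m\geq3$ orbits. Let $W\cong C\wr\perm(m)$ be the group of permutations of $P$ commuting with $C$, composed from right to left.

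For $e,f\in P$ in different orbits, the \emph{transposition} $\tau(e,f)\in W$ exchanges $e^c$ and $f^c$ for all $c\in C$ and fixes all other points. A \emph{matching} is a product, possibly empty, of transpositions with disjoint supports. For $c\in C$, the element $\rho(e,c)\in W$ sends $e^d$ to $e^{cd}$ for all $d\in C$ and fixes all other points. The map $c\mapsto\rho(e,c)$ is a homomorphism, and for $w\in W$ we have
$$w\tau(e,f)w^{-1}=\tau(we,wf),\qquad w\rho(e,c)w^{-1}=\rho(we,c).$$

\begin{lemma}\label{twelve}
Let $C_0\subseteq C$ and suppose that every element of $C$ has the form $[b_1,b_2]c_0$ with $b_1,b_2\in C$ and $c_0\in C_0$. Then for every $w\in W$ there is $c_0\in C_0$ such that, for all $f\in P$, the element $w\rho(f,c_0)^{-1}$ is a product of $12$ matchings.
\end{lemma}

\begin{proof}
Every permutation is a product of two elements of order at most 2. So there is a product $v$ of two matchings such that $wv$ permutes the $m$ orbits cyclically. Choose $e\in P$ and write $(wv)^me=e^c$. Then $wv=\rho(e,c)z$, where $z$ permutes the orbit representatives $e,wve,\dots,(wv)^{m-1}e$ cyclically, and so is a product of two matchings. Thus $w$ is the product of $\rho(e,c)$ and four matchings. Write $c=[b_1,b_2]c_0$.

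If $e'$ is not in the orbit of $e$, $\tau=\tau(e,e')$ and $b\in C$, then
$$\rho(e,b)\rho(e',b)^{-1}=\rho(e,b)\tau\rho(e,b)^{-1}\cdot\tau$$
is a product of two transpositions. Hence
$$\rho(e,[b_1,b_2])=[\rho(e,b_1),\rho(e,b_2)\rho(e',b_2)^{-1}]$$
is a product of four transpositions. Passing through another orbit if necessary, we also see that $\rho(e,c_0)\rho(f,c_0)^{-1}$ is a product of at most four transpositions. The result follows, since conjugates of matchings are matchings.
\end{proof}

The next lemma allows us to perform many transpositions simultaneously. Its proof uses the rounding argument of Beck and Fiala \cite{BF}.

\begin{lemma}\label{parallel}
Let $H_0,H_1\leq W$, let $l,u,\kappa$ be positive integers and fix $i_1,\dots,i_l\in\{0,1\}$. Let $w=\tau_1\cdots\tau_s$ be a product of disjoint transpositions. Suppose that for each $j$ there is a random set $Z_j$ of at most $u$ orbits such that
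\begin{enumerate}
\item $\tau_j$ can always be written as $h_1\cdots h_l$, with each $h_r\in H_{i_r}$ supported on $Z_j$;
\item $\sum_j\Pr(O\in Z_j)\leq\kappa$ for every orbit $O$.
\end{enumerate}
Then $w$ is a product of at most $lu(\kappa+2u)$ elements of $H_0\cup H_1$.
\end{lemma}

\begin{proof}
Start with the variables $z_{j,Z}=\Pr(Z_j=Z)$, and call $\sum_j\sum_{Z\ni O}z_{j,Z}$ the load of $O$. Suppose that exactly $v>0$ variables are fractional, that is, different from 0 and 1. At most $v/2$ indices $j$ have a fractional variable, and fewer than $v/2$ loads involve more than $2u$ fractional variables. We can therefore move the fractional variables along a line, preserving these loads and all the equations $\sum_Zz_{j,Z}=1$, until one of them becomes 0 or 1.

Repeating this, we end with one choice of $Z_j$ for each $j$. A load changes only after it has come to involve at most $2u$ fractional variables, so every orbit lies in at most $\kappa+2u$ chosen sets. Hence the indices can be coloured greedily with $u(\kappa+2u)$ colours so that sets of the same colour are disjoint. Elements with disjoint supports commute, so the product of the $\tau_j$ of any one colour lies in $H_{i_1}\cdots H_{i_l}$.
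\end{proof}

\begin{prop}\label{sltwo}
Let $p$ be a sufficiently large prime and $G$ the largest 2-generated direct power of $S=\ssl(2,2^p)$. Then $\Delta(G)$ is connected and $\diam(\Delta(G))<1600$.
\end{prop}

\begin{proof}
Put $q=2^p$ and $C=\aut(S)$, and let $P$ be the set of ordered generating pairs of $S$. By \cite{Ha}, $G=S^m$, and $(x_1,\dots,x_m)$ and $(y_1,\dots,y_m)$ generate $G$ if and only if the pairs $(x_i,y_i)$ represent all $m$ orbits of $C$ on $P$. So $W$ acts transitively on the generating pairs of $G$. Let $H_0$ and $H_1$ be the subgroups of $W$ preserving, respectively, the first and the second entry of every member of $P$. An element of $H_0\cup H_1$ changes at most one entry of a generating pair of $G$. It therefore suffices to write every $w\in W$ as a product of $1585$ elements of $H_0\cup H_1$.

The maximal subgroups of $S$ are Borel subgroups and dihedral groups of order $2(q\pm1)$. An element $x\neq1$ lies in at most two of the former and $O(q)$ of the latter, so $\langle x,z\rangle=S$ for all but $O(q^2)$ elements $z$. Moreover, its stabiliser $C_x$ has order at most $p(q+1)$, and a nontrivial automorphism fixes at most $q+1$ elements of $S$.

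Consider a matching and one of its transpositions $\tau(e,e')$, with $e=(x,y)$ and $e'=(x',y')$. If $x=x'$, then $\tau(e,e')\in H_0$. Otherwise put $f=(x,z)$ and $f'=(x',z)$. These two pairs are $C$-conjugate for at most $p(q+1)^2$ elements $z$, and each lies in a given orbit for at most $p(q+1)$ elements $z$. Since $|S|=q^3-q$, there are at least $|S|/2$ elements $z$ for which $e,f,f',e'$ lie in four different orbits on $P$. Choose one uniformly at random. Then
$$\tau(e,e')=\sigma\,\tau(f,f')\,\sigma,\qquad \sigma=\tau(e,f)\tau(e',f')\in H_0,\quad \tau(f,f')\in H_1.$$

Let $O$ be an orbit with first entries in $x^C$. At most $|S|/|C_x|$ orbits have first entries in $x^C$. Each occurs at most once in the matching, and then selects $O$ with probability at most $2|C_x|/|S|$. Counting also the occurrence of $O$ itself, we can apply Lemma \ref{parallel} with $l=3$, $u=4$ and $\kappa=3$. So every matching is a product of $132$ elements of $H_0\cup H_1$.

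Every element of $S$ is a commutator, so Lemma \ref{twelve} applies with $C_0$ the group of field automorphisms. If the first entry of $f\in P$ is a nontrivial element of $\ssl(2,2)$, then $\rho(f,c_0)\in H_0$ for all $c_0\in C_0$. This gives $12\cdot132+1=1585$ factors.
\end{proof}

\section{A problem in network routing}\label{networks}

In Proposition \ref{sltwo} we alternated between two fixed subgroups of $W$. When we lift a walk from a nontrivial quotient, each vertex of the walk provides its own subgroup, and this can be used only once. We now deal with this situation.

A \emph{network} of length $k$ consists of a finite group $C$, $C$-sets $X_0,\dots,X_k$ of the same size $n$ (the \emph{layers}), and nonempty $C$-invariant sets of edges $E_i\subseteq X_{i-1}\times X_i$ on which $C$ acts freely. We require that a vertex $x$ have the same number $d(x)$ of neighbours in each adjacent layer. Then all the $E_i$ have the same number $m$ of orbits. Given $\eps>0$, call $x$ \emph{heavy} if $d(x)\geq(1-\eps)n$. We speak of an \emph{$\eps$-network} if:
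\begin{enumerate}
\item[(N1)] $n\geq1/\eps$, $n\leq|C|\leq n^{1.01}$, and $|C_x|\leq n^{0.45}$ for all but at most $\eps n$ vertices $x$ in each layer;
\item[(N2)] every vertex $x$ has at least $(1-\eps)d(x)$ heavy neighbours in each adjacent layer.
\end{enumerate}
By (N2) every layer contains a heavy vertex, and hence at least $(1-\eps)^2n$ heavy vertices. So $|E_i|\geq(1-3\eps)n^2$, and $n^{0.98}\leq m\leq n$ if $\eps$ is small.

Let $P$ and $W$ be as in Section \ref{example}, for this value of $m$. A \emph{state} on $X_i$ is a $C$-equivariant map $\phi\colon P\to X_i$ with $|\phi^{-1}(x)|=d(x)$ for all $x$. Since $\phi^{-1}(x)$ is a free $C_x$-set, the states on $X_i$ are exactly the maps $\phi w$ with $w\in W$. A \emph{routing} is a sequence of states $\phi_0,\dots,\phi_k$ such that each $(\phi_{i-1},\phi_i)$ is a bijection from $P$ to $E_i$.

Given a routing, put $W_i=\{w\in W\mid\phi_iw=\phi_i\}$. If $w_i\in W_i$ for $0<i<k$, then
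\begin{equation}\label{switch}
\phi_0,\quad \phi_1,\quad \phi_2w_1,\quad \phi_3w_2w_1,\quad\dots,\quad \phi_kw_{k-1}\cdots w_1
\end{equation}
is again a routing, because the terms with indices $i$ and $i+1$ are obtained by composing $\phi_i$ and $\phi_{i+1}$ with the same element $w_i\cdots w_1$.

The \emph{quotient} of the network is the multigraph whose nodes and arcs are the $C$-orbits of vertices and edges. An interior node $x^C$ has $d(x)/|C_x|$ arcs on each side. Hence any family of arc-disjoint paths from the first layer to the last extends to a partition of all arcs into $m$ such paths. Each path lifts to the network, starting at any vertex of its first node, and the $C$-translates of these lifts form a routing.

\begin{lemma}\label{transport}
In an $\eps$-network of length $4$, let $\phi$ be a state on $X_0$ and $\psi$ a state on $X_4$. Let $A,B\subseteq P$ be $C$-invariant, with $|A|\geq|B|+8\eps|P|$. Then there is a routing from $\phi$ to $\psi w$ for some $w\in W$ with $wB\subseteq A$.
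\end{lemma}

\begin{proof}
Take two random steps towards $X_0$ from a vertex $z\in X_2$ with $d(z)>0$. By (N2), the law $\mu_z$ of the endpoint is within $2\eps$ of the uniform law in total variation. The law $x\mapsto d(x)/|P|$ is an average of the $\mu_z$, so it is within $4\eps$ of each of them.

For each $e\in B$ send one unit of flow from $\phi(e)$ to $X_2$, dividing it equally among the forward edges at each step. For $B=P$ every edge would carry exactly one unit, so in general it carries at most one. The amount reaching $z$ is
$$d(z)\sum_{x:\,d(x)>0}\mu_z(x)\frac{|B\cap\phi^{-1}(x)|}{d(x)}\leq d(z)\left(\frac{|B|}{|P|}+4\eps\right).$$
The same construction, run backwards from $A$ and $\psi$, brings at least $d(z)(|A|/|P|-4\eps)$ units to $z$. For each $z$, scale down the part of the second flow that reaches $z$ so that the two amounts agree, and reverse it. We obtain a $C$-invariant flow in which each point of $B$ sends one unit, each point of $A$ receives at most one, and each edge carries at most one.

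Add to the quotient an entry arc and an exit arc for every orbit on $P$, attached according to $\phi$ and $\psi$. Every node now has equally many incoming and outgoing arcs. Our flow descends to this multigraph. By the integrality theorem for flows, there are arc-disjoint paths joining all the entry arcs of $B$ to exit arcs of $A$. Extend them to a partition of all arcs into paths, and lift these paths starting from $\phi$. The final state is $\psi w$, where $w$ takes the entry orbit of each path to its exit orbit.
\end{proof}

The next lemma is the main step. We embed in the network a random structure on which only two subgroups alternate, so that Lemma \ref{parallel} becomes available.

\begin{lemma}\label{absorber}
There are absolute constants $\ell$ and $\eta>0$ with the following property. If $\eps$ is small enough, every $\eps$-network of length $\ell$ has a routing and a $C$-invariant set $A\subseteq P$, with $|A|\geq\eta|P|$, such that $W_{\ell-1}\cdots W_1$ contains every matching supported on $A$.
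\end{lemma}

\begin{proof}
Put $\ell=40000$, $\theta=1/(100\ell)$, $\eta=\theta/3$, $r=\lfloor\sqrt{\theta m}\rfloor$ and $[r]=\{1,\dots,r\}$. In this proof $o(1)$ refers to $\eps\to0$. Choose elements $s_{ab}\in C$ and $x_{i,a}\in X_i$, for $a,b\in[r]$ and $0\leq i\leq\ell$, independently and uniformly at random. On the free $C$-set $P_0=[r]^2\times C$ define
$$\lambda_0(a,b,c)=(a,c),\qquad\lambda_1(a,b,c)=(b,s_{ab}c),$$
$$\phi_i(a,b,c)=\begin{cases}(x_{i,a})^c&\text{if $i$ is even,}\\ (x_{i,b})^{s_{ab}c}&\text{if $i$ is odd.}\end{cases}$$
Thus $\phi_i$ factors through $\lambda_0$ or $\lambda_1$, according to the parity of $i$.

\smallskip
\noindent a) Call the orbit $(a,b)$ of $P_0$ \emph{sound} if, for every $i$, its image under $(\phi_{i-1},\phi_i)$ lies in $E_i$ and is not the image of any other orbit.

Fix $a,b,i$. The image $(x,y)$ of $(a,b,1)$ is uniform in $X_{i-1}\times X_i$. With probability $1-o(1)$ it is an edge and $|C_x|,|C_y|\leq n^{0.45}$. Given this, an orbit $(a',b')$ with $a'\neq a$ and $b'\neq b$ has the same image with probability $|C|/n^2\leq1/m$. Each of the fewer than $2r$ remaining orbits has the same image with probability at most $n^{-0.55}$. Since $r^2\leq\theta m$ and $r\leq n^{1/2}$, a given orbit fails to be sound with probability at most $\ell\theta+o(1)$.

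\smallskip
\noindent b) Let $e=(a_0,b_0,c)\in P_0$. A random \emph{chain} $e=e_0,e_1,\dots,e_6$ is obtained by choosing $a_1,a_2,a_3,b_1,b_2,b_3\in[r]$ independently and uniformly. Its terms lie in the orbits
$$(a_0,b_0),\ (a_0,b_1),\ (a_1,b_1),\ (a_1,b_2),\ (a_2,b_2),\ (a_2,b_3),\ (a_3,b_3),$$
and they are determined by requiring that $e_{j-1}$ and $e_j$ have the same image under $\lambda_0$ for $j$ odd, and under $\lambda_1$ for $j$ even. The last coordinate of $e_6$ is
\begin{equation}\label{word}
s_{a_3b_3}^{-1}s_{a_2b_3}\,s_{a_2b_2}^{-1}s_{a_1b_2}\,s_{a_1b_1}^{-1}s_{a_0b_1}\,c.
\end{equation}
With probability $1-o(1)$ the $a_j$ are distinct and the $b_j$ are distinct. For fixed $a_3\neq a_0$ and $b_3\neq b_0$ there are $M=(r-2)^2(r-3)^2$ such chains. Given two of them, some $s_{ab}$ occurs exactly once in the word \eqref{word} of the first and not in that of the second. So the two words take the same value with probability $1/|C|$.

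If $\mu$ is the distribution of the $M$ values, it follows that the expectation of $\sum_{c'}\mu(c')^2$ is at most $1/|C|+1/M$. By the Cauchy--Schwarz inequality, the expected total variation distance of $\mu$ from the uniform law is at most $\sqrt{|C|/M}=o(1)$. Hence the expected distance of the law of $e_6$ from the uniform law on $P_0$ is $o(1)$.

Call a chain \emph{admissible} if its seven orbits are distinct and sound. Let $\nu_e(f)$ be the probability that a random chain from $e$ is admissible and ends at $f$, and put
$$\delta(e)=1-\sum_{f\in P_0}\min\left(\nu_e(f),\frac1{|P_0|}\right).$$
The orbits visited by a chain do not depend on the $s_{ab}$ or the $x_{i,a}$. So by a) the expectation of $\delta(e)$ is at most $7\ell\theta+o(1)<1/8$. By Markov's inequality we can fix the $s_{ab}$ and the $x_{i,a}$ so that the $C$-invariant set $A=\{e\mid\delta(e)\leq1/4\}$ has at least $|P_0|/2\geq\eta|P|$ elements.

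\smallskip
\noindent c) Let $P_1\supseteq A$ be the union of the sound orbits. These orbits give arc-disjoint paths in the quotient. We may therefore identify $P_1$ with a subset of $P$ and extend the maps $\phi_i|_{P_1}$ to a routing. For $j\in\{0,1\}$, let $H_j$ be the group of elements of $W$ which are supported on $P_1$ and preserve $\lambda_j$. Then $H_j\leq W_i$ whenever $i\equiv j\pmod2$.

Let $\tau(e,e')$ be a transposition in a matching supported on $A$. We have $\sum_f\min(\nu_e(f),\nu_{e'}(f))\geq1/2$. Choose $f$ with probability proportional to this minimum, and then choose uniformly an admissible chain from $e$ to $f$ and one from $e'$ to $f$. Every chain is selected with at most twice the probability it has in b). For an admissible chain $e_0,\dots,e_6$, the transpositions $\sigma_j=\tau(e_{j-1},e_j)$ lie alternately in $H_0$ and $H_1$, and
$$\tau(e_0,e_6)=\sigma_6\cdots\sigma_2\sigma_1\sigma_2\cdots\sigma_6.$$
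Since $\tau(e,e')=\tau(e,f)\tau(e',f)\tau(e,f)$, we get an expression with $33$ factors, supported on at most $13$ orbits.

For each $j$ and each orbit $O$, the probabilities in b) that $e_j\in O$, summed over all starting orbits, add up to 1. So Lemma \ref{parallel} applies with $l=33$, $u=13$ and $\kappa=14$. The matching is thus a product of $17160$ elements of $H_0\cup H_1$, and it lies in $W_{\ell-1}\cdots W_1$.
\end{proof}

\begin{prop}\label{routing}
There are absolute constants $\eps>0$ and $k_0\geq3$ with the following property. Suppose that an $\eps$-network of length $k\geq k_0$ also satisfies:
\begin{enumerate}
\item[(N3)] every element of $C$ has the form $[b_1,b_2]c_0$, where $c_0$ fixes a vertex of positive degree in $X_1\cup X_2$.
\end{enumerate}
Then every state on $X_0$ is joined to every state on $X_k$ by a routing.
\end{prop}

\begin{proof}
Put $s=\lceil8/\eta\rceil$ and $k_0=2+12\binom s2(\ell+4)$. Take $\eps\leq\eta/16$ so small that Lemma \ref{absorber} applies and $m\geq s$. Partition $P$ into $C$-invariant sets $Q_1,\dots,Q_s$ of size at most $\eta|P|/4$. List the sets $Q_i\cup Q_j$ with $i<j$, and repeat the whole list $12$ times.

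Starting from the given state $\phi_0$, choose any routing as far as $X_2$. Then use $\ell+4$ further steps for each set $B$ in the list, as follows. Lemma \ref{absorber} gives a routing $\psi_0,\dots,\psi_\ell$ and a set $A$ for the last $\ell$ of these steps. By Lemma \ref{transport}, in the first four steps we can pass from the current state to $\psi_0w$, with $wB\subseteq A$. Continue with $\psi_1w,\dots,\psi_\ell w$. The product of the corresponding groups $W_i$ contains every matching supported on $w^{-1}A$, and so every matching supported on $B$. When the list is exhausted, extend the routing arbitrarily to $X_k$.

Every matching is a product of commuting matchings, one supported on each $Q_i\cup Q_j$. So $W_{k-1}\cdots W_3$ contains every product of $12$ matchings. If $c_0$ is as in (N3), then it fixes $\phi_i(f)$ for some $f\in P$ and $i\in\{1,2\}$, and hence $\rho(f,c_0)\in W_i$. By Lemma \ref{twelve}, $W_{k-1}\cdots W_1=W$. Now \eqref{switch} gives a routing from $\phi_0$ to any state on $X_k$.
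\end{proof}

\section{Groups with a unique minimal normal subgroup}\label{monolithic}

We need the following form of Gasch\"utz's lemma \cite{Ga}; see \cite[Lemma 6]{CL1} and \cite[Section 2]{Lu1}.

\begin{lemma}\label{gaschutz}
Let $N$ be normal in a finite group $G$, let $X\subseteq G$, and suppose that $\langle X,g_1,\dots,g_j\rangle N=G$. The number of $(n_1,\dots,n_j)\in N^j$ with $\langle X,g_1n_1,\dots,g_jn_j\rangle=G$ depends only on $G$, $N$, $X$ and $j$.
\end{lemma}

Thus, if $G$ is 2-generated, every non-isolated element of $G/N$ has a non-isolated preimage. Also, if $x$ is non-isolated, every walk starting at $xN$ lifts to a walk starting at $x$. The first remark shows that if $N\leq K$ and $(G,K)$ has the $k_0$-lifting property, then so does $(G/N,K/N)$.

In this section $L$ is a 2-generated finite group with a unique minimal normal subgroup $N=S_1\times\dots\times S_t$, where each $S_i$ is isomorphic to a nonabelian simple group $S$. We regard $L$ as a subgroup of $\aut(N)$, and put
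$$n=|N|,\qquad C=C_{\aut(L)}(L/N)=\{c\in\aut(N)\mid[c,L]\leq N\}.$$
A walk $g_0N,\dots,g_kN$ in $L/N$ defines a network, in which $X_i=g_iN$ and the edges are the generating pairs of $L$. The condition on degrees holds by Lemma \ref{gaschutz}. Below, $o(1)$ refers to $n\to\infty$, uniformly in $L$ and the walk. We use the following known results, where $k(H)$ is the number of conjugacy classes of $H$.

\begin{enumerate}
\item[(S1)] $\out(S)$ is soluble and has order $O(\log|S|)$. Every almost simple group $H$ satisfies $k(H)\leq|H|^{0.41}$ \cite{FG}.
\item[(S2)] Two independent random elements from prescribed cosets of $S$ in $\aut(S)$ generate a subgroup containing $S$ with probability at least $\pi_S$, where $\pi_S>0$ \cite{DVL1} and $\pi_S\to1$ as $|S|\to\infty$ \cite{LS,LM}.
\item[(S3)] There is $\pi_0>0$ such that, if $S$ is of Lie type and sufficiently large and $1\neq x\in\aut(S)$, then $x$ and a random element of any prescribed coset of $S$ generate a subgroup containing $S$ with probability at least $\pi_0$ \cite{FGG}.
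\item[(S4)] An element of $\perm(r)$ with $o(r)$ fixed points and a random permutation generate a subgroup containing $\alt(r)$ with probability tending to 1 \cite{BH}.
\item[(S5)] Two commuting elements of $\out(S)$ have commuting preimages in $\aut(S)$ \cite{CLN}. Every automorphism of $S$ fixes a nontrivial element \cite{Ro}. Every element of $S$ is a commutator \cite{LOST}.
\end{enumerate}

\begin{lemma}\label{fewcycles}
Suppose that $t\geq2$, that $\langle g,y\rangle N=L$, and that $y$ has $c\leq(t+1)/2$ cycles on $\{S_1,\dots,S_t\}$. Then a random $x\in gN$ satisfies $\langle x,y\rangle=L$ with probability $1-o(1)$.
\end{lemma}

\begin{proof}
Put $J=\langle x,y\rangle$ and note that $t-c\geq t/4$. The restrictions $x|_{S_i}$ are independent, and each is uniform in a fixed class of isomorphisms modulo inner automorphisms.

The Schreier graph of $x$ and $y$ on the $t$ factors is connected and does not depend on the choice of $x$. It has a spanning tree with exactly $c-1$ edges labelled $x$. Each of the other $t-c+1$ edges labelled $x$ closes a loop based at $S_1$, and so gives an automorphism of $S_1$ induced by $N_J(S_1)$. Conditionally on the restrictions along the tree, these automorphisms are independent and uniform in cosets of $S$. Grouping them in pairs and using (S2), we see that $N_J(S_1)$ induces all inner automorphisms of $S_1$, except with probability at most
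$$(1-\pi_S)^{\lfloor(t-c+1)/2\rfloor}=o(1).$$

Suppose that it does, and that $J$ lies in a maximal subgroup $M$ of $L$. Then $MN=L$, and the projection of $M\cap N$ to $S_1$ is normal in $S_1$. So either $M\cap N=1$, or $M\cap N$ is a proper subdirect product of the $S_i$. The $N$-class of $M$ has at most $|N:M\cap N|$ members, and each contains $x$ with probability $1/|N:M\cap N|$. Hence $J$ lies in some member of this class with probability at most
$$f(M)=\Pr_{v\in N}(y\in M^v).$$
We claim that each of the two types gives at most $t|\out(S)|$ classes, and that $f(M)\leq|S|^{-\gamma(t-c)}$ for an absolute constant $\gamma>0$. This proves the lemma, since $2t|\out(S)|n^{-\gamma/4}=o(1)$.

\smallskip
\noindent a) Assume $M\cap N=1$. Put $Q=N_L(S_1)/N\cong N_M(S_1)$. The $N$-class of $M$ is determined by the resulting homomorphism $Q\to\aut(S_1)$, taken up to inner automorphisms of $S_1$ \cite[Theorem 2]{AS}. Its image contains $S_1$. It therefore induces an isomorphism from a factor of a fixed chief series of $Q$ onto $S_1$, and it is determined by this isomorphism. Since $\out(S)$ is soluble and $2^t$ does not divide $t!$, the group $Q$ has fewer than $t$ nonabelian chief factors. This bounds the number of classes. As $|M\cap yN|=1$, we have $f(M)\leq|C_N(y)|/n\leq|S|^{c-t}$.

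\smallskip
\noindent b) Assume $M\cap N$ is subdirect. It is a product of full diagonal subgroups $D_B$ over the blocks $B$ of an $L$-invariant partition of the factors. The blocks have size $b\geq2$, and $M=N_L(M\cap N)$. By the maximality of $M$, the only proper invariant refinement of the partition consists of singletons. Choose $S_j\neq S_1$ in the block of $S_1$. The $L$-translates of the pair $\{S_1,S_j\}$ then form a graph whose components are the blocks. So the $N$-class of $M$ is determined by $j$ and by the isomorphism $S_1\to S_j$ defined by $M\cap N$, taken modulo inner automorphisms. This bounds the number of classes.

For random $v\in N$ the subgroups $D_B^v$ are independent, and each is uniform among $|S|^{b-1}$ conjugates. Consider an orbit of $\langle y\rangle$ consisting of $h$ blocks, and suppose that $y$ has $c'$ cycles on their union. It suffices to show that $y$ permutes the corresponding $D_B^v$ with probability at most $|S|^{-\gamma(bh-c')}$.

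If $h\geq2$, one of these subgroups determines the others, so the probability is at most $|S|^{-(b-1)(h-1)}\leq|S|^{-bh/4}$. Let $h=1$, and let $z$ be the automorphism of $S^b$ induced by $y$. At most $|S|$ elements of $zS^b$ normalise $D_B$, and $|C_{S^b}(z)|\leq|S|^{c'}$. So the probability is at most $|S|^{1+c'-b}$, which is enough if $b-c'\geq2$. There is nothing to prove if $b=c'$.

Finally, if $h=1$ and $b-c'=1$, then $z$ exchanges two factors. After a suitable identification it acts on their product as $(s_1,s_2)\mapsto(s_2^\beta,s_1)$. The projection of $D_B^v$ to this product is $\{(s,s^\alpha)\mid s\in S\}$, with $\alpha$ uniform in a coset of $S$ in $H=\aut(S)$. It is $z$-invariant only if $\alpha^2=\beta^{-1}$. By the Frobenius--Schur formula and (S1), this equation has at most
$$\sum_{\chi\in\mathrm{Irr}(H)}\chi(1)\leq\sqrt{k(H)|H|}\leq|H|^{0.705}$$
solutions, so its probability is at most $|S|^{-1/4}$ when $S$ is large. For every $S$ the probability is less than 1, since $(\alpha s)^2=\alpha^2$ for all $s\in S$ would force $\alpha$ to invert every element of $S$. A suitable $\gamma$ therefore exists.
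\end{proof}

Let $t\geq2$ and $\langle g,h\rangle N=L$, and suppose that $g$ and $h$ have $c_1$ and $c_2$ cycles on the factors. Transitivity gives $(t-c_1)+(t-c_2)\geq t-1$. So Lemma \ref{fewcycles} shows that
\begin{equation}\label{oneside}
\text{in one of any two adjacent layers, every vertex has degree $(1-o(1))n$.}
\end{equation}

\begin{lemma}\label{verify}
Let $\eps>0$. If $n$ is large enough, the network of any walk of length at least $2$ in $L/N$ satisfies {\rm(N1)}, {\rm(N2)} and {\rm(N3)}.
\end{lemma}

\begin{proof}
(N1) An element of $C$ which normalises $S_1$ and induces an inner automorphism on it does the same for every $S_i$, by the transitivity of $L$. So $N\leq C$ and $|C:N|\leq t|\out(S)|\leq n^{0.01}$. The number of $N$-classes in a coset of $N$ is at most $k(N)\leq n^{0.41}$, so the average of $|C_N(x)|$ over a layer is at most $n^{0.41}$. Hence all but at most $n^{0.97}$ vertices of a layer satisfy $|C_N(x)|\leq n^{0.44}$, and then $|C_x|\leq n^{0.45}$.

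\smallskip
(N2) By (S2) if $t=1$, and by \eqref{oneside} if $t\geq2$, we have $|E_i|=(1-o(1))n^2$. So all but $o(n)$ vertices of each layer are heavy. If $t\geq2$, then (N2) follows in both directions from this and \eqref{oneside}. If $t=1$ and $S$ is of Lie type, it follows from (S3), since every vertex of positive degree is nontrivial and so has degree at least $\pi_0n$.

It remains to consider $N=\alt(r)$. Let $x\neq1$ and let $Y$ be an adjacent layer. We show that $d(x)\geq r^{-6}n$. If $x=(i\ j)$ and $Y$ contains the $r$-cycles, use the $r$-cycles taking $i$ to $j$. Otherwise choose a prime $p$ with $r/2<p\leq r-3$, and let $y\in Y$ have cycle type $(p,r-p)$ or $(p,r-p-1,1)$, according to the parity of $Y$. If $x$ is a transposition, we are in the first case. We can make $\langle x,y\rangle$ transitive by prescribing which cycles of $y$ contain at most four points moved by $x$. A power of $y$ is a $p$-cycle, so $\langle x,y\rangle$ is then primitive, and it contains $\alt(r)$ by Jordan's theorem. This gives at least $r^{-6}n$ neighbours.

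By (S4), a vertex which is not heavy has more than $\sqrt r$ fixed points. There are at most $2n/\lfloor\sqrt r\rfloor!=o(r^{-6}n)$ such permutations, and (N2) follows.

\smallskip
(N3) Every element of $N$ is a commutator. So, given $c\in C$, it suffices to find $c_0\in cN$ fixing a vertex of positive degree in $X_1\cup X_2$.

We first show that any two commuting elements of $\out(N)=\out(S)\wr\perm(t)$ have commuting preimages in $\aut(S)\wr\perm(t)$. Up to conjugation by the base group, a homomorphism $\mathbb Z^2\to H\wr\perm(t)$ amounts to an action of $\mathbb Z^2$ on $t$ points together with, for one point in each orbit, an arbitrary homomorphism from its stabiliser to $H$. These stabilisers are isomorphic to $\mathbb Z^2$, so by (S5) their homomorphisms to $\out(S)$ lift to $\aut(S)$, as required.

Thus in each layer some vertex is fixed by an element of $cN$. If $t\geq2$, we conclude by \eqref{oneside}. If $t=1$, we have seen that all nontrivial vertices have positive degree. So we are done unless $X_1=S$, and in that case $c$ itself fixes a nontrivial element of $X_1$ by (S5).
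\end{proof}

The crown-based power $L_\delta$ is the group of tuples in $L^\delta$ whose entries are all congruent modulo $N$.

\begin{prop}\label{nonabelian}
There is an absolute constant $n_0$ such that, if $|N|>n_0$ and $L_\delta$ is 2-generated, then $(L_\delta,N^\delta)$ has the $k_0$-lifting property.
\end{prop}

\begin{proof}
The elements $(x_1,\dots,x_\delta)$ and $(y_1,\dots,y_\delta)$ generate $L_\delta$ if and only if the $(x_j,y_j)$ are generating pairs of $L$ lying in distinct $C$-orbits \cite[Section 2]{DVL2}. Take a walk of length $k\geq k_0$ in $L/N$ and form its network. Then $\delta\leq m$ and $L_m$ is 2-generated. By the remark after Lemma \ref{gaschutz} we may assume $\delta=m$.

Fix orbit representatives $e_1,\dots,e_m$ in $P$, and identify an equivariant map $\phi\colon P\to X_i$ with $(\phi(e_1),\dots,\phi(e_m))\in L_m$. The lifts of the walk are then exactly the routings. A non-isolated element over either end of the walk is an end of some lift, by Lemma \ref{gaschutz}, so it is a state. Now apply Lemma \ref{verify} and Proposition \ref{routing}.
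\end{proof}

\section{Common complements in linear algebra}\label{linear}

For soluble groups, walks of length 3 are lifted through abelian crowns in \cite[Section 4]{Lu1}. We need a version in which the first cohomology group may be nonzero.

\begin{lemma}\label{three}
Let $T$ be a vector space of finite dimension at least $n$ over $\mathbb F_q$, and let $A_1,A_2,A_3$ be subspaces of dimension at most $n$. Some subspace of codimension $n$ meets every $A_i$ trivially, except possibly when $q=2$, the $A_i$ are distinct of dimension $n$, and $\dim(A_1+A_2+A_3)=n+1$.
\end{lemma}

\begin{proof}
Build the subspace one vector at a time. At each step we must avoid three proper subspaces, and these cover $T$ only if $q=2$ and they are distinct hyperplanes. So we may assume that $q=2$, that the $A_i$ have dimension $n$, and that their sum has dimension at least $n+2$. We may replace $T$ by this sum. Repeatedly factoring out a vector outside $A_1\cup A_2\cup A_3$, we reduce to $\dim T=n+2$.

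Now $A_i$ is the radical of an alternating form $\omega_i$ of rank 2, and $\langle v,v'\rangle$ complements $A_i$ if and only if $\omega_i(v,v')=1$. For any alternating form $\omega$, the mean of $(-1)^{\omega(v,v')}$ is $2^{-\ran\omega}$. So the proportion of pairs $(v,v')$ spanning a common complement is
$$\frac18\Big(\frac14+\sum_{i<j}2^{-\ran(\omega_i+\omega_j)}-2^{-\ran(\omega_1+\omega_2+\omega_3)}\Big).$$
This is positive unless $\omega_3=\omega_1+\omega_2$. In that case $\omega_1+\omega_2$ has rank 2, so $\omega_1=f\wedge f_1$ and $\omega_2=f\wedge f_2$ for some nonzero linear forms $f,f_1,f_2$. Then $f$ vanishes on all three $A_i$, contrary to $T=A_1+A_2+A_3$.
\end{proof}

\begin{prop}\label{abelian}
Let $V$ be a finite faithful irreducible module for a group $H$, with $|V|>4$. If $V^\delta\rtimes H$ is 2-generated, then $(V^\delta\rtimes H,V^\delta)$ has the $3$-lifting property.
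\end{prop}

\begin{proof}
Put $F=\End_H(V)$, $n=\dim_FV$, $Z=\der(H,V)$ and $m=2n-\dim_FZ$. The maximal subgroups supplementing $V^\delta$ have the form
$$\Big\{h(v_1,\dots,v_\delta)\ \Big|\ \zeta(h)+\sum_jc_jv_j=0\Big\},\qquad\zeta\in Z,\quad 0\neq(c_j)\in F^\delta.$$
Associate with $h(v_1,\dots,v_\delta)$ the kernel of the linear map
$$Z\oplus F^\delta\to V,\qquad(\zeta,(c_j))\mapsto\zeta(h)+\sum_jc_jv_j.$$
Two elements lying over a generating pair of $H$ generate $V^\delta\rtimes H$ if and only if their kernels meet trivially. Such elements exist exactly when $\delta\leq m$, so we may assume $\delta=m$. Then $T=Z\oplus F^m$ has dimension $2n$, and the kernels of non-isolated elements have dimension $n$. By \cite{GH}, $\dim_FH^1(H,V)\leq n/2$, whence $m\geq n/2$. As $|V|>4$, either $|F|>2$ or $m\geq2$.

By Lemma \ref{gaschutz} it suffices to lift a walk $h_0,h_1,h_2,h_3$ of length 3. Put $K_i=\{\zeta\in Z\mid\zeta(h_i)=0\}$, so that $K_{i-1}\cap K_i=0$ and $\dim Z/K_i\leq n$. In particular $\dim K_i\leq n$. Every $n$-dimensional $U\leq T$ with $U\cap Z=K_i$ is the kernel of an element over $h_i$, since the injection $Z/K_i\to V$ extends to an isomorphism $T/U\to V$. We are thus given such subspaces $U_0$ and $U_3$, and must find $U_1$ and $U_2$ with $U_{i-1}\cap U_i=0$ for $1\leq i\leq3$.

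Construct $U_2$ from $K_2$ one vector at a time, keeping $U_2\cap U_3=0$ and $U_2\cap Z=K_2$. At each step only two proper subspaces have to be avoided. If $\dim K_2<n$ and $U_0+Z\neq T$, choose the first vector outside $(U_3+K_2)\cup(U_0+Z)$. When $|F|=2$ we have $m\geq2$, and this choice ensures that
$$U_0\leq Z,\quad\text{or}\quad U_2\leq Z,\quad\text{or}\quad\dim(U_0+U_2+Z)\geq\dim Z+2.$$
So the images of $U_0$, $U_2$ and $Z$ in $T/K_1$ are not in the exceptional position of Lemma \ref{three}. Take for $U_1/K_1$ the subspace given by that lemma.
\end{proof}

\section{Proof of Theorems \ref{main} and \ref{lifting}}

We recall the theory of crowns for arbitrary finite groups; see \cite{DL} or \cite[Section 1.3]{BE}. Two chief factors of $G$ are \emph{equivalent} if they are $G$-isomorphic, or are $G$-isomorphic to the two minimal normal subgroups of a primitive quotient of $G$. For a non-Frattini chief factor $A$, put $L_A=A\rtimes G/C_G(A)$ if $A$ is abelian, and $L_A=G/C_G(A)$ otherwise. Up to isomorphism, $L_A$ depends only on the equivalence class of $A$.

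Let $R_G(A)$ be the intersection of the normal subgroups $X$ such that $G/X\cong L_A$ and the socle of $G/X$ is equivalent to $A$. Then $G/R_G(A)$ is a crown-based power of $L_A$, and all its minimal normal subgroups are equivalent to $A$. If $A$ is abelian, this quotient has the form $A^\delta\rtimes G/C_G(A)$. Its socle is denoted by $I_G(A)/R_G(A)$. For each maximal subgroup $M$ of $G$ there is a non-Frattini chief factor $B$ with $R_G(B)\leq M$ and $|G:M|\leq|B|$.

The next lemma is a variant of \cite[Lemma 1.3.6]{BE} in which we control the choice of the crown.

\begin{lemma}\label{peel}
Let $G\neq1$ be a finite group with $\frat(G)=1$. Choose a non-Frattini chief factor $A$ with $|L_A|$ maximal, and put $R=R_G(A)$ and $I=I_G(A)$. There is a normal subgroup $U$ of $G$ such that $I=R\times U$ and every maximal subgroup of $G$ contains $R$ or $U$.
\end{lemma}

\begin{proof}
Let $Y$ be the intersection of the $R_G(B)$ with $B$ not equivalent to $A$. Every maximal subgroup contains $R$ or $Y$, so $R\cap Y=1$. It suffices to show that $I\leq RY$, since we can then take $U=I\cap Y$.

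Otherwise $G/Y$ has a chief factor equivalent to $A$. Now $G/Y$ is a subdirect product of quotients $L_B$ whose socles are not equivalent to $A$. So one of these quotients has a chief factor $A'$ equivalent to $A$ and lying above its socle. The socle centralises $A'$, and so does $A'$ itself if it is abelian. In both cases $|L_A|\leq|L_B|/|B|$, contrary to the choice of $A$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{lifting}]
Let $k_0$ and $n_0\geq4$ be as in Propositions \ref{routing} and \ref{nonabelian}, and put $b=n_0\cdot n_0!$. Let $a$ be the index, in the free group of rank 2, of the intersection of all subgroups of index at most $b$.

We argue by induction on $|G|$. If $U\leq K$ and both $(G,U)$ and $(G/U,K/U)$ have the $k_0$-lifting property, then so does $(G,K)$. If $|G|\leq a$ we take $K=1$. So it suffices to assume $|G|>a$ and find a normal subgroup $U\neq1$ such that $(G,U)$ has the $k_0$-lifting property. If $\frat(G)\neq1$, we can take $U=\frat(G)$.

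Assume $\frat(G)=1$, and let $A,R,I,U$ be as in Lemma \ref{peel}. If $|A|\leq n_0$, then $|L_A|\leq b$. By the choice of $A$, all maximal subgroups of $G$ then have index at most $b$, and so $|G|\leq a$. Hence $|A|>n_0$. By Proposition \ref{nonabelian} or Proposition \ref{abelian}, the pair $(G/R,I/R)$ has the $k_0$-lifting property.

Let $g_0U,\dots,g_kU$ be a walk with $k\geq k_0$, and let $x\in g_0U$ and $y\in g_kU$ be non-isolated. The walk $g_0I,\dots,g_kI$ lifts to a walk from $xR$ to $yR$ in $G/R$. Since $I=R\times U$, its terms can be written uniquely as $x_iR$ with $x_i\in g_iU$, and then $x_0=x$ and $x_k=y$. The elements $x_{i-1}$ and $x_i$ generate $G$ both modulo $R$ and modulo $U$. By Lemma \ref{peel} no maximal subgroup contains both of them, so they generate $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The cyclic case is clear. Otherwise let $K$ be as in Theorem \ref{lifting}, and put $D=\max(a,k_0+1)$. Suppose that $x$ and $y$ are non-isolated and that $xK$ and $yK$ are joined by a walk. A shortest such walk has length less than $a$. Going back and forth along a generating pair if necessary, we get one of length between $k_0$ and $D$, and this lifts to a walk from $x$ to $y$. So every component has diameter at most $D$. All non-isolated elements in one coset of $K$ lie in the same component, so there are at most $a$ components.
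\end{proof}

\begin{proof}[Proof of Corollary \ref{connected}]
Here $G/K$ is soluble, so any two of its non-isolated elements are joined by a walk \cite{CL1}. We conclude as in the previous proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{expander}]
Let $\widetilde G$ be the quotient of the free group of rank 2 by the intersection of the kernels of all its epimorphisms onto $G$. There are as many epimorphisms $\widetilde G\to G$ as generating pairs of $G$, and their kernels intersect trivially. They therefore take any generating pair of $\widetilde G$ to all the generating pairs of $G$. Hence all generating pairs of $\widetilde G$ satisfy the same relations, and $\aut(\widetilde G)$ is transitive on them.

Let $\widetilde\Omega$ be a component of $\Delta(\widetilde G)$ lying over $\Omega$. By Lemma \ref{gaschutz}, two edges of $\Omega$ with a common vertex have equally many preimages in $\widetilde\Omega$. So all edges of $\Omega$ do, and it suffices to prove the statement for $\widetilde\Omega$. This graph is vertex-transitive and edge-transitive, and we use a standard averaging argument (compare \cite{BS}).

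Suppose that $\widetilde\Omega$ has $e$ edges and that $A$ contains a proportion $\alpha\leq1/2$ of its vertices. A random shortest path between two independent random vertices uses each edge with the same probability, which is at most $D/e$. It uses an edge leaving $A$ with probability at least $2\alpha(1-\alpha)\geq\alpha$. So at least $\alpha e/D=\vol(A)/2D$ edges leave $A$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{profinite}]
Suppose that the images of two non-isolated elements are joined by a walk in every finite continuous quotient of $G$. By Theorem \ref{main} these walks can be taken of length at most $D$, and by compactness the two elements are joined by such a walk in $G$. This bounds the diameters. Among any $D+1$ non-isolated elements, some two are joined in a cofinal family of finite quotients, and hence in all of them. So there are at most $D$ components.
\end{proof}

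\end{document}
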